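\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\rr}{\mathbb R}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\ff}{\varphi}
\newcommand{\bc}{\bar c}
\newcommand{\bn}{\bar N}
\newcommand{\yy}{\mathscr Y}
\newcommand{\uu}{\mathscr U}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\title{Terminal damping of solitary waves of the rotation-modified Benjamin-Ono and Ostrovsky equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

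\begin{abstract}
We prove that weak rotation destroys the Benjamin-Ono and Korteweg-de Vries solitons in finite time. A solution that starts $L^2$-close to a soliton stays close to the sum of a soliton and a train of small long waves. The amplitude of the soliton follows the linear (deep water) or quadratic (shallow water) law predicted by formal asymptotics, up to and including the time of extinction.
\end{abstract}

\section{Introduction}
We study the rotation-modified Benjamin-Ono (RMBO) equation
\begin{equation}\label{rmbo}
(u_t-\mathscr H u_{xx}+(u^2)_x)_x=\ga u,\qquad x\in\rr,\ t>0,
\end{equation}
where $\mathscr H$ is the Hilbert transform, together with the Ostrovsky equation
\begin{equation}\label{ost}
(u_t+u_{xxx}+(u^2)_x)_x=\ga u .
\end{equation}
They describe long internal waves in a rotating ocean, in deep water \cite{G} and in shallow water \cite{O} respectively. The Coriolis parameter $\ga>0$ is small. With $D=\mathscr H\partial_x=|\partial_x|$, both take the form
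\begin{equation}\label{eq}
u_t=V(u)+\ga w,\qquad V(u)=\partial_x(D^\al u-u^2),\qquad w=\partial_x^{-1}u,
\end{equation}
where $\al=1$ for \eqref{rmbo} and $\al=2$ for \eqref{ost}. The momentum $\int u^2\dd x$ is conserved.

For $\ga=0$ one recovers the Benjamin-Ono (BO) and Korteweg-de Vries (KdV) equations. Their solitons $Q_c(x-ct)$ solve $D^\al Q_c+cQ_c=Q_c^2$. With $M(c)=\int Q_c$ and $N(c)=\int Q_c^2=cM(c)$, we have
\[
Q_c=\frac{2c}{1+c^2x^2},\quad M=2\pi\quad(\al=1);\qquad
Q_c=\frac{3c}{2}\operatorname{sech}^2\frac{\sqrt c\,x}{2},\quad M=6\sqrt c\quad(\al=2).
\]
The basic question about \eqref{eq} is what weak rotation does to these waves. When the two dispersive terms have the opposite relative sign, solitary waves persist. Esfahani and Levandosky \cite{EL} constructed them in deep water, gave criteria for their stability, and showed that they tend to BO solitons as $\ga\to0$; see \cite{LV} for shallow water. With the oceanic sign considered here, stationary solitary waves are ruled out by the antisoliton theorem of Leonov \cite{Le} and Galkin and Stepanyants \cite{GS}; see also \cite[Section 3]{EL}.

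In the oceanic case the soliton is expected to radiate long waves and to vanish in finite time. This is called \emph{terminal damping}. It was derived by formal asymptotics by Grimshaw, He and Ostrovsky \cite{GHO} for \eqref{ost}, and by Grimshaw, Smyth and Stepanyants \cite{GSS} for \eqref{rmbo}; see \cite{GH,GHJ} for simulations and experiments. The predicted speed at time $t$ is $\bc(\ga t)$, where
\begin{equation}\label{law}
\frac{\dd}{\dd\tau}N(\bc)=-M(\bc)^2,\qquad \bc(0)=c_0 .
\end{equation}
Explicitly,
\begin{equation}\label{explicit}
\bc(\tau)=c_0\Big(1-\frac{\tau}{\tau_*}\Big)^{\al},\qquad
\tau_*=\frac{c_0}{2\pi}\quad(\al=1),\qquad \tau_*=\frac{\sqrt{c_0}}{2}\quad(\al=2).
\end{equation}
To our knowledge this law has not been proved for either equation. The weak rotation limits in \cite{LV,Ts} concern bounded time intervals, on which the soliton does not change. Large adiabatic changes of solitons have been justified for other perturbations, such as slowly varying media \cite{Ho,HZ,Mu} and multiplicative forcing \cite{WH}. The present problem has three further difficulties. The perturbation $\ga\partial_x^{-1}$ is unbounded on $L^2$. The conserved energy contains $\|D^{\al/2}u\|^2-\ga\|w\|^2$, which is indefinite. Finally, the radiation is not small in $L^2$, since in the end it carries all the momentum.

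In Theorem \ref{main} we prove \eqref{explicit} for both equations on the whole interval $0\le t\le\tau_*/\ga$, and we determine the spectrum of the radiation. The initial data need only be close to a soliton in $L^2$, at a distance independent of $\ga$.

The proof has two parts. In Sections 3--5 we derive the damping law, assuming that the radiation is small in $L^2+L^\infty$. We define the speed by the eigenvalue of the Lax operator, as in the formal theory of \cite{KM,KN}. We use Kato's smoothing identity \cite{Ka,GV} in moving frames, in the spirit of \cite{MM,KeM}. The shape of the wave is controlled through Wu's identity \cite{Wu,Sun,BKV} for BO, and through the Miura map for KdV, as in \cite{MV,BK}. In Sections 6 and 7 we show that the radiation does remain small. The main observation is that a decelerating source cannot focus the waves it emits. We therefore replace the path of the soliton by a concave envelope, and obtain the bound $O(\sqrt\ga)$ for the emitted field. This is exactly what is needed to close a relative entropy estimate, of the kind used in \cite{Da}, on times of order $1/\ga$.

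\section*{Notations}
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\rr)$, $\|\cdot\|_p$ for the $L^p$ norm, $\jp x=(1+x^2)^{1/2}$ and $\widehat g(\xi)=\int g\,\ee^{-\ii x\xi}\dd x$. The projection onto the Hardy space $L^2_+$ is $\Pi=\frac12(1+\ii\mathscr H)$, where $\mathscr H$ has kernel $1/(\pi(x-x'))$. We set
\[
\yy=L^2+L^\infty,\qquad X_s=\{g\in H^s;\ \partial_x^{-1}g\in H^s\},\qquad X_\infty=\bigcap_sX_s .
\]
The space $X_\infty$ is dense in $L^2$. Solutions are real valued, and $Q_0=0$. The derivative of a map $P$ at $u$ in the direction $\phi$ is $\dd P[\phi]$. Throughout,
\[
h=\sqrt\ga,\qquad \tau=\ga t .
\]
A function of time is regarded as a function of $t$ or of $\tau$ as convenient. A dot always means $\dd/\dd t$.

\section{Terminal Damping}
We first record that smooth solutions are global.

\begin{proposition}
For $u_0\in X_\infty$, equation \eqref{eq} has a unique solution $u\in C([0,\infty);X_\infty)$ with $u(0)=u_0$.
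\end{proposition}
\begin{proof}
Both equations are locally well-posed in $X_s$ for $s>3/2$ \cite{LM1,LM2}. It therefore suffices to bound each $\|w\|_{H^j}$ on bounded time intervals. For $j=0$ we use
\[
\frac{\dd}{\dd t}\|w\|^2=-2\int wu^2\dd x\le 2\|w\|^{1/2}\|u_0\|^{5/2}.
\]
For $j\ge1$, the flow of $V$ conserves a functional $E_j=\|\partial_x^ju\|^2+P_j(u)$ with
\[
|P_j(u)|+|\dd P_j[w]|\le C(\|w\|_{H^j})(1+\|u\|_{H^j})^{3/2}.
\]
For KdV these are the classical invariants. For BO one takes $E_j=2\|L_u^j\Pi u\|^2$, with $L_u$ as in \eqref{lax}; see \cite{KLV}. Since $(\partial_x^ju,\partial_x^jw)=0$, we have $\dot E_j=\ga\,\dd P_j[w]$ along \eqref{eq}. The bounds follow from Gronwall's inequality and induction on $j$.
\end{proof}

Our main result is the following.

\begin{theorem}\label{main}
Let $\al\in\{1,2\}$, $c_0>0$ and $\e>0$, and let $\bc$ and $\tau_*$ be given by \eqref{explicit}. There exist $\delta>0$ and $C>0$ with the following property. Suppose that
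\begin{equation}\label{data}
0<\ga<\delta,\qquad u_0\in X_\infty,\qquad \|u_0-Q_{c_0}\|<\delta,
\end{equation}
and let $u$ be the solution of \eqref{eq}. Then there are $y(t)\in\rr$ and $r(t)\in L^2$ such that, for all $0\le t\le\tau_*/\ga$,
\begin{enumerate}[(i)]
\item $\big\|u(t)-Q_{\bc(\ga t)}(\cdot-y(t))-r(t)\big\|\le\e$ and $\big|\ga y(t)-\int_0^{\ga t}\bc\,\dd\tau\big|\le\e$;
\item $\|r(t)\|_\infty\le C\sqrt\ga$;
\item for every $k>0$,
\[
\bigg|\frac1{2\pi}\int_{|\xi|\le k\sqrt\ga}|\widehat r(t,\xi)|^2\dd\xi-\Big(N(c_0)-N\big(\max\{\bc(\ga t),k^{-2}\}\big)\Big)_+\bigg|\le\e .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
At $t=\tau_*/\ga$ the solution is within $\e$, in $L^2$, of a function of amplitude $O(\sqrt\ga)$, so the soliton has disappeared. Part (iii) says that the momentum lost at speed $c$ is found at the wave number $\sqrt{\ga/c}$.
\end{remark}
\begin{remark}
No bound on $\partial_x^{-1}u_0$ or on derivatives of $u_0$ is assumed. The Ostrovsky equation is globally well-posed in $L^2$ \cite{Ts}. Hence for $\al=2$ the theorem extends by density to $u_0\in L^2$, and in particular to $u_0=Q_{c_0}$. The theorem gives no rate of convergence. It also says nothing about later times, when the wave packets computed in \cite{GH} emerge.
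\end{remark}

Until the last step of the proof we fix $\tau_1\in(0,\tau_*)$, and we put $J=[\bc(\tau_1),c_0]$ and $c_1=\frac12\bc(\tau_1)$. Constants $C$ depend only on $c_0$, $\tau_1$ and fixed cutoff functions. The symbol $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly over all $\ga$ and $u_0$ satisfying \eqref{data}. It is also uniform in time, unless a norm in time is specified.

\section{The Lax Eigenvalue}
For real $u\in L^2$ consider the self-adjoint operator
\begin{equation}\label{lax}
L_ug=-\ii g'-\Pi(ug)\ \text{ on }L^2_+\quad(\al=1),\qquad
L_ug=-g''-\tfrac13ug\ \text{ on }L^2\quad(\al=2).
\end{equation}
Its eigenvalues are conserved by the flow of $V$. For $u=Q_b$ the spectrum consists of $[0,\infty)$ and the simple eigenvalue $-b/(2\al)$, whose normalized eigenfunction has square modulus $Q_b/M(b)$. These facts are classical for KdV; for BO see \cite{Sun,KLV}.

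For a small $\nu>0$, depending only on $c_0$ and $\tau_1$, let
\[
\dist(u)=\inf_{b\in J,\,a\in\rr}\|u-Q_b(\cdot-a)\|_\yy,\qquad
\uu=\{u\in L^2;\ \|u\|^2\le N(c_0)+1,\ \dist(u)\le2\nu\}.
\]
Let $u\in\uu$, and let $(b,a)$ attain the infimum. Since $\|\phi g\|\le C\|\phi\|_\yy\|g\|_{H^1}$, regular perturbation theory applies. Thus $L_u$ has a simple eigenvalue
\[
\lambda=-\frac{c}{2\al},\qquad c=c(u)=b+O(\nu),
\]
and the rest of its spectrum lies in $[-C\nu,\infty)$. Let $f$ be a normalized eigenfunction and $\rho=|f|^2$. Up to a phase, $f$ is $O(\nu)$-close in $H^\al$ to the eigenfunction of $Q_b(\cdot-a)$, and
\begin{equation}\label{gap}
\|g\|_{H^\al}\le C\|(L_u-\lambda)g\|\qquad\text{for }g\perp f .
\end{equation}
Both $c$ and $\rho$ depend smoothly on $u\in L^2$, and
\begin{equation}\label{dc}
\dd c[\phi]=\frac{2M(c)}{N'(c)}\int\phi\rho\,\dd x .
\end{equation}
The factor in front equals $2$ if $\al=1$ and $4/3$ if $\al=2$.

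Fix an odd $\sigma\in C_c^\infty(-1,1)$, not identically zero, with $\sigma\ge0$ on $(0,1)$. Then $\int Q_b\sigma'>0$. By the implicit function theorem there is a locally unique $y=y(u)=a+O(\nu)$ such that
\begin{equation}\label{orth}
\int u(x)\sigma(x-y)\dd x=0 .
\end{equation}
A small change of $u$ in $\yy$ changes $c$ and $y$ by at most a constant times its norm. We write
\[
z=x-y,\qquad \eta=u-Q_c(z),\qquad\text{so that}\quad\|\eta\|_\yy\le C\nu .
\]
In the proofs of this section we take $y=0$.

Part (ii) of the next lemma is Wu's identity \cite{Wu} with its equality case \cite{Sun}, extended to $L^2$ in \cite{BKV}. We include a proof because we need the uniform bounds in (i).

\begin{lemma}\label{bo}
Let $\al=1$ and $u\in\uu$. Then
\begin{enumerate}[(i)]
\item $\|\jp zf\|_\infty+\|zf'\|\le C$;
\item $\|u\|^2-N(c)=2\|\Pi u-(\Pi u,f)f\|^2$, and this vanishes only if $\eta=0$;
\item $-2\int zu\rho'\dd x=c$.
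\end{enumerate}
\end{lemma}
\begin{proof}
Let $n=(1-\ii\epsilon z)^{-1}\in L^2_+$, with $0<\epsilon<1$. Since $zn(z)-z'n(z')=(z-z')n(z)n(z')$, we have $[zn,\Pi]\phi=\frac{\ii}{2\pi}n\int n\phi$ and $(zn)'=n^2$. Put
\[
a_\epsilon=\frac1{2\pi\ii\lambda}\int nuf\,\dd x,\qquad g_\epsilon=znf-a_\epsilon n .
\]
Then $(L_u-\lambda)g_\epsilon=-\ii n^2f-a_\epsilon L_un$, which is bounded in $L^2$. By \eqref{gap}, the component of $g_\epsilon$ orthogonal to $f$ is bounded in $H^1$. The component along $f$ is bounded as well, because $g_\epsilon$ is bounded on $[-1,1]$ and $\int_{-1}^1\rho\ge1/C$. As $\epsilon\to0$ we have $L_un\to-\Pi u$, and we obtain
\begin{equation}\label{zf}
zf=a_0+g,\qquad\|g\|_{H^1}\le C,\qquad(L_u-\lambda)g=a_0\Pi u-\ii f .
\end{equation}
This gives (i).

Pairing the last equation with $f$ gives $|\int uf|^2=-2\pi\lambda=\frac12N(c)$. Since $\|u\|^2=2\|\Pi u\|^2$, the identity in (ii) follows. If $\Pi u$ is a multiple of $f$, then $a_0\Pi u-\ii f$ is both parallel and orthogonal to $f$, so it vanishes. Then $g=z_0f$ for some $z_0\in\mathbb C$, and \eqref{zf} gives $\Pi u=\ii/(z-z_0)$. Thus $u$ is a soliton and $\eta=0$.

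Finally, let $f_s=s^{1/2}f(s\,\cdot)$. The function $s\mapsto(L_uf_s,f_s)$ has a minimum at $s=1$. Its derivative there is $\lambda-\int zu\rho'$, which proves (iii).
\end{proof}

For $\al=2$ we take $f>0$ and set $\kappa=\sqrt c/2$ and $m=f'/f$. Then $u$ and its Darboux transform $\tilde u$ are
\begin{equation}\label{miura}
u=3(\kappa^2-m^2)-3m',\qquad \tilde u=3(\kappa^2-m^2)+3m' .
\end{equation}
It is classical that $\tilde u$ solves the KdV equation whenever $u$ does. Indeed, $m$ then solves a modified KdV equation that is invariant under $m\mapsto-m$ \cite{Mi}.

\begin{lemma}\label{kdv}
Let $\al=2$, $u\in\uu$ and $m_0=-\kappa\tanh\kappa z$. Then
\begin{enumerate}[(i)]
\item $m-m_0\in H^1$, $\|m-m_0\|_\infty+\|\tilde u\|_\yy\le C\nu$, and $f\le C\ee^{-\kappa|z|/2}$;
\item $\|u\|^2-N(c)=\|\tilde u\|^2$;
\item $\|\eta\|_{L^2(|z|\le\ell)}\le C_\ell\|\tilde u\|_{L^2(|z|\le\ell)}$ for every $\ell\ge1$.
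\end{enumerate}
\end{lemma}
\begin{proof}
The equation for $d=m-m_0$ is $d'+2m_0d=-d^2-\eta/3$. On $[0,\infty)$ consider its integral form
\[
d(z)=\int_z^\infty\frac{Q_c(s)}{Q_c(z)}\Big(d^2+\frac\eta3\Big)(s)\,\dd s .
\]
The kernel is at most $4\ee^{-2\kappa(s-z)}$. By contraction there is a solution in $L^2\cap L^\infty$ with $\|d\|_\infty\le C\nu$. Then $\exp\int_0^z(m_0+d)$ is a decaying solution of the eigenvalue equation, hence a multiple of $f$. The same argument applies on $(-\infty,0]$. Since $\tilde u=-\eta-6(m+m_0)d$, we obtain (i).

Part (ii) follows by integrating the identity
\begin{equation}\label{diff}
\tilde u^2-u^2=36\,(\kappa^2m-m^3/3)' .
\end{equation}

By (i), $m$ vanishes at some $z_1=O(\nu)$. We have $m'=m^2-\kappa^2+\tilde u/3$, and $m_0(\cdot-z_1)$ solves the same equation without $\tilde u$. Gronwall's inequality bounds $m-m_0(\cdot-z_1)$ on $[-\ell,\ell]$ by $C_\ell\|\tilde u\|_{L^2(-\ell,\ell)}$. Since $u=6(\kappa^2-m^2)-\tilde u$, the same bound holds for $u-Q_c(\cdot-z_1)$ in $L^2(-\ell,\ell)$. By \eqref{orth} it then holds for $|z_1|$, and (iii) follows.
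\end{proof}

\begin{lemma}\label{compact}
For each $\e>0$ there is $\mu>0$ such that $u\in\uu$ and $\|u\|^2-N(c(u))\le\mu$ imply $\|\eta\|\le\e$.
\end{lemma}
\begin{proof}
Let $u_n\in\uu$ satisfy $y(u_n)=0$ and $\|u_n\|^2-N(c(u_n))\to0$. Along a subsequence, $u_n\rightharpoonup u\in\uu$ with $y(u)=0$, and $c(u_n)\to c$. The eigenfunctions converge weakly in $H^\al$, and locally uniformly, to a nonzero limit. Passing to the limit in the eigenvalue equation gives $c(u)=c$. By Lemmas \ref{bo} and \ref{kdv},
\[
N(c)\le\|u\|^2\le\lim\|u_n\|^2=N(c).
\]
Hence $u=Q_c$ and the convergence is strong.
\end{proof}

\section{Local Smoothing}
From now on $u$ solves \eqref{eq}, with \eqref{data} and $\delta$ small. Let $T\in(0,\tau_1]$ be the largest number such that
\begin{equation}\label{boot}
\dist(u)\le\nu\qquad\text{for }0\le\tau\le T .
\end{equation}
We shall prove in Section 7 that $T=\tau_1$. We write $L^p_\tau=L^p((0,T),\dd\tau)$.

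On $[0,T]$ the parameters $c$ and $y$ are $C^1$, with $c(0)=c_0+o(1)$ and $y(0)=o(1)$. Since $\dd c[V(u)]=0$, formula \eqref{dc} gives the exact equation
\begin{equation}\label{cdot}
\frac{\dd c}{\dd\tau}=\frac{2M(c)}{N'(c)}\int w\rho\,\dd x .
\end{equation}
Differentiating \eqref{orth} gives $\dot y\int u\sigma'=\int(u^2\sigma'-uD^\al\sigma'-\ga u\,\partial_x^{-1}\sigma)$. By the equation for $Q_c$,
\begin{equation}\label{ydot}
|\dot y-c|\le C\|\jp z^{-1}\eta\|+C\ga\le C\nu .
\end{equation}
For $\al=2$ the weighted norm may be replaced by the norm of $L^2(|z|\le1)$. In particular $\dot y\ge c_1$.

\begin{lemma}\label{kato}
Let $\theta\in C_c^\infty(\rr)$ be real, $\Psi(X)=\int_{-\infty}^X\theta^2$, $\ell\ge1$, and let $a(t)$ be Lipschitz. Evaluate $\theta$ and $\Psi$ at $X=(x-a)/\ell$, and put $v=\theta u$. Then
\[
\frac{\dd}{\dd t}\int\Psi u^2=-\frac1\ell\Big[\dot a\|v\|^2+(\al+1)\|D^{\al/2}v\|^2-\frac43\int uv^2+\ga\int\theta^2w^2\Big]+\mathscr R,
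\]
where
\[
|\mathscr R|\le C\ell^{-3}\Big(1+\int\jp X^{-3/2}|u|\,\dd x\Big)^2\le C\ell^{-2}.
\]
\end{lemma}
\begin{proof}
Everything follows by integration by parts, except the dispersive term for $\al=1$. In that case, for $\ell=1$ and $a=0$, the remainder is the quadratic form of $[\Psi,\partial_xD]+2\theta D\theta$. This operator has kernel
\[
\frac2\pi\,\frac{\Psi(X)-\Psi(X')-\theta(X)\theta(X')(X-X')}{(X-X')^3}.
\]
The numerator vanishes to third order on the diagonal. For large $|X|+|X'|$ it is bounded, and it vanishes unless $|X-X'|\ge\frac12(|X|+|X'|)$. So the kernel is at most $C\jp X^{-3/2}\jp{X'}^{-3/2}$ in modulus. Scaling gives the first bound, and the Cauchy-Schwarz inequality gives the second.
\end{proof}

Fix $\theta_0\in C_c^\infty$, equal to $1$ for $1\le|X|\le2$ and supported in $\frac12\le|X|\le3$. Define
\[
v_\ell=\theta_0(z/\ell)u,\qquad A_a=\int\jp{h(x-a(t))}^{-3/2}|u|\,\dd x,\qquad W(\tau,Z)=w(t,y+Z/h).
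\]
Note that $u\,\dd x=W_Z\,\dd Z$.

\begin{lemma}\label{smooth}
There is $\ell_0\ge1$ such that the following hold.
\begin{enumerate}[(i)]
\item $\int_0^T\|v_\ell\|_{H^{1/2}}^2\dd\tau\le C(\ga\ell+\ell^{-2})$ for all $\ell\ge2\ell_0$.
\item $\|A_a\|_{L^2_\tau}\le C$ for every Lipschitz path $a$ with $\dot a\ge c_1$.
\item $\|W(\cdot,Z)\|_{L^2_\tau}\le C\jp Z^{3/2}$ for all $Z$, and $\|W(\cdot,Z)\|_{L^2_\tau}=o(1)$ locally uniformly in $Z>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In Lemma \ref{kato}, suppose that $\dot a\ge c_1$ and that $v$ is supported in $|z|\ge\ell_0$. Then $|\int uv^2|\le C(\nu+\ell_0^{-2})\|v\|^2_{H^{1/2}}$, with $C$ independent of $\theta$. For $\ell_0$ large and $\nu$ small this term is absorbed. Integration in time gives
\begin{equation}\label{flux}
\int_0^T\Big(\|v\|_{H^{1/2}}^2+\ga\int\theta^2w^2\Big)\dd\tau\le C\ga\ell\int\Psi u_0^2+C\ell\int_0^T|\mathscr R|\,\dd\tau .
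\end{equation}

Let $K=1+\|A_y\|_{L^2_\tau}$, which is finite. Take $a=y$ and $\theta=\theta_0$. Use the first bound for $\mathscr R$ if $\ell\le1/h$, and the second if $\ell\ge1/h$. We get
\[
\int_0^T\|v_\ell\|^2_{H^{1/2}}\dd\tau\le C(\ga\ell+K^2\ell^{-2}),
\]
and therefore
\begin{equation}\label{dyadic}
\Big\|\int_{\ell\le|z|\le2\ell}|u|\,\dd x\Big\|_{L^2_\tau}\le C(h\ell+K\ell^{-1/2}).
\end{equation}
Multiply by $\jp{h\ell}^{-3/2}$ and sum over $\ell=2^j\ell_1$, $j\ge0$. The region $|z|\le\ell_1$ contributes at most $C\ell_1^{1/2}$ to $A_y$, so $K\le C\ell_1^{1/2}+C\ell_1^{-1/2}K$. Choosing $\ell_1$ large gives $K\le C$. This proves (i), and (ii) for $a=y$.

For a general path it suffices to bound $\int_{|x-a|\le1/h}|u|\,\dd x$ in $L^2_\tau$, since we can then sum over the paths $a+j/h$, $j\in\mathbb Z$. At each time this window either lies in $|z|\le4/h$, or is the window around one of the paths
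\[
a_+=\max\{a,y+3/h\},\qquad a_-=\min\{a,y-3/h\}.
\]
The first case is controlled by $A_y$. Along $a_\pm$ we apply \eqref{flux} with $\ell=1/h$, and with $\theta$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. This gives $\int_0^T\|v\|^2\dd\tau\le Ch$, and (ii) follows.

Finally take $a=y$, $\ell=1/h$ and $\theta\in C_c^\infty(0,\infty)$. Then $\int\Psi u_0^2=o(1)$ and $\int_0^T|\mathscr R|\,\dd\tau\le Ch^3$. Dividing \eqref{flux} by $h$, we obtain
\[
\int_0^T\!\!\int\theta^2(W_Z^2+W^2)\,\dd Z\,\dd\tau=o(1).
\]
This gives the second claim in (iii). The first follows from $|W(\tau,Z)-W(\tau,1)|\le C\jp Z^{3/2}A_y$.
\end{proof}

\section{The Damping Law}
In this section we determine the motion of the soliton on $[0,T]$.

\begin{theorem}\label{near}
We have $c=\bc+o(1)$ on $[0,T]$, and $\dd c/\dd\tau=\bc'+o(1)$ in $L^2_\tau$.
\end{theorem}

We first show that the core of the wave is a soliton at most times. We also locate it to within a bounded number of wavelengths $1/h$ of the radiation.

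\begin{lemma}\label{relax}
We have $\|\jp z^{-1}\eta\|=o(1)$ in $L^2_\tau$. Moreover, there is a $C^1$ path $y^\sharp$ such that
\begin{equation}\label{sharp}
h|y^\sharp-y|=o(1),\qquad|\dot y^\sharp-c|\le C\nu,\qquad\|\dot y^\sharp-c\|_{L^2_\tau}\le Ch .
\end{equation}
\end{lemma}
\begin{proof}
Since $\|\eta\|\le C$, for the first claim it suffices to show that $\|\eta\|_{L^2(|z|\le\ell)}=o(1)$ in $L^2_\tau$ for each fixed $\ell$.

\medskip\noindent\emph{The case $\al=1$.}
Let $\Phi\in C_c^\infty$ satisfy $\Phi(Z)=Z$ on $[-1,1]$. Put
\[
\phi=h^{-1}\Phi(hz),\qquad y^\sharp=y+\int\phi\rho\,\dd x .
\]
By Lemma \ref{bo}(i), $|y^\sharp-y|\le C\log(1/h)$. We have
\begin{equation}\label{three}
\dot y^\sharp=\dot y\Big(1-\int\phi'\rho\Big)+\int\phi\,\dd\rho[V(u)]+\ga\int\phi\,\dd\rho[w].
\end{equation}
The first term is $O(h)$, because $\rho\le C\jp z^{-2}$.

For the second term, differentiate the identity $\int\rho\,V(u)=0$ in the direction $\phi$. By \eqref{dc}, $\dd\rho$ is a Hessian, so it is symmetric. Hence
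\[
\int\phi\,\dd\rho[V(u)]=-\int\rho\,D\phi'-2\int\phi u\rho' .
\]
Here $\|D\phi'\|_\infty\le Ch$. Replacing $\phi$ by $z$ in the last integral costs at most $C\int_{|z|\ge1/h}|u||f||zf'|\le Ch$. By Lemma \ref{bo}(iii), the second term is $c+O(h)$.

For the third term, $\dd\rho[w]=2\operatorname{Re}(\bar fg)$, where $g\perp f$ and $(L_u-\lambda)g$ is the component of $\Pi(wf)$ orthogonal to $f$. This component does not change if a constant is subtracted from $w$. By \eqref{gap} and Hardy's inequality,
\[
\|g\|\le C\|z^{-1}(w-w(y))\|\le C\|u\| .
\]
Since $\|\phi f\|\le Ch^{-1/2}$, the third term is $O(h^{3/2})$. Thus $\dot y^\sharp=c+O(h)$, and \eqref{sharp} holds.

Now apply Lemma \ref{kato} with $a=y^\sharp$ and $\ell=1/h$. Take $0\le\theta\le1$ equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. We get
\[
\int_0^T\Big(\dot y^\sharp\|v\|^2+2\|D^{1/2}v\|^2-\frac43\int uv^2\Big)\dd\tau\le Ch .
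\]
We have $v\in\uu$ and $y(v)=y$. Also $c(v)=c+O(h)$, since $\|(u-v)f\|\le Ch$. The function $(u-v)v^2$ is supported in $1\le|hz|\le4$, so its integral is $O(h)$ in $L^1_\tau$ by Lemma \ref{smooth}(i). We may therefore replace the integrand by
\[
c(v)\|v\|^2+2\|D^{1/2}v\|^2-\frac43\int v^3=4\Big(\big(L_v+\tfrac12c(v)\big)\Pi v,\Pi v\Big),
\]
where we used $\int v^3=3\int v|\Pi v|^2$. By the spectral gap and Lemma \ref{bo}(ii), this is at least $C^{-1}(\|v\|^2-N(c(v)))\ge0$. Chebyshev's inequality and Lemma \ref{compact} give $\|v-Q_c(z)\|=o(1)$ in $L^2_\tau$. Since $v=u$ for $|z|\le1/h$, the first claim follows.

\medskip\noindent\emph{The case $\al=2$.}
Let $\psi=\ell_2\tanh(z/\ell_2)$ with $\ell_2$ large and fixed, and let $v=(\psi')^{1/2}\tilde u$. By \eqref{diff},
\[
I:=\int\psi\tilde u^2=\int\psi u^2-36\int\psi'(\kappa^2m-m^3/3),
\]
since the boundary terms cancel. Clearly $|I|\le C$. We split $\dot I$ into the contributions of $\dot y$, $V(u)$ and $\ga w$.

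Under the flow of $V$ the function $\tilde u$ solves KdV. So the first two contributions add up to
\[
-\dot y\|v\|^2-3\|v_x\|^2+\frac43\int\tilde uv^2+O(\ell_2^{-2})\|v\|^2\le-\frac{c_1}2\|v\|^2,
\]
where we used $\|\tilde u\|_\yy\le C\nu$.

For the third we use the second expression for $I$. Let $\bar w=\int w\rho$, so that $\dd(\kappa^2)[w]=\bar w/3$. Linearizing \eqref{miura} gives
\[
\dd m[w](z)=\frac1{3f(z)^2}\int_z^{\pm\infty}f^2(w-\bar w),
\]
with either sign. We have $|w-\bar w|\le C\jp z^{1/2}$. Choosing the sign of $z$ and using Lemma \ref{kdv}(i), we get $|\dd m[w]|\le C\jp z^{1/2}$. Also $2\int\psi uw=-\int\psi'w^2\le0$. Altogether,
\[
\dot I\le-\frac{c_1}2\|v\|^2+C\ga\,(1+|W(\tau,0)|).
\]
By Lemma \ref{smooth}(iii), $\int_0^T\|v\|^2\dd\tau\le C\ga$. By Lemma \ref{kdv}(iii), the $L^2_\tau$ norm of $\|\eta\|_{L^2(|z|\le\ell)}$ is at most $C_\ell h$. This proves the first claim. By the local form of \eqref{ydot}, it also proves \eqref{sharp} with $y^\sharp=y$.
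\end{proof}

\begin{proof}[Proof of Theorem \ref{near}]
For fixed $Z_0>0$ and large fixed $\ell$, write
\[
w(y)=W(\tau,Z_0)-\int_0^\ell u\,\dd z-\int_\ell^{Z_0/h}u\,\dd z .
\]
We estimate each term in $L^2_\tau$. The first is $o(1)$ by Lemma \ref{smooth}(iii). The first integral is $\frac12M(c)+O(1/\ell)+o(1)$ by Lemma \ref{relax}. The second integral is $O(Z_0+\ell^{-1/2})$ by \eqref{dyadic}. Since $Z_0$ and $\ell$ are arbitrary, $w(y)=-\frac12M(c)+o(1)$ in $L^2_\tau$.

Next consider $\int(w-w(y))\rho$. Since $|w-w(y)|\le C|z|^{1/2}$ and $\rho\le C\jp z^{-2}$, the region $|z|>\ell$ contributes $O(\ell^{-1/2})$. Applying \eqref{gap} to the component orthogonal to $f$ of the eigenfunction of $Q_c(z)$ gives
\[
\|\rho-Q_c(z)/M(c)\|_1\le C\|\jp z^{-1}\eta\| .
\]
So on $|z|\le\ell$ we may replace $\rho$ by $Q_c/M(c)$ and $w-w(y)$ by $\int_0^zQ_c$, with an error $o(1)$ in $L^2_\tau$. The resulting integral vanishes by parity. Now \eqref{cdot} becomes
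\[
\frac{\dd c}{\dd\tau}=-\frac{M(c)^2}{N'(c)}+o(1)\quad\text{in }L^2_\tau .
\]
The theorem follows from \eqref{law} and Gronwall's inequality.
\end{proof}

\section{Radiation}
Seen from the scale $1/h$, the term $(u^2)_x$ in \eqref{eq} is a moving point source. We now construct the field that it emits. The speed $c$ need not be monotone, so we first modify the path of the source on a small set of times.

Let $Y(\tau)=\int_0^\tau c$. Let $\tilde Y$ be its least concave majorant on $[0,T]$, and let $\mathscr B=\{\tilde Y>Y\}$.

\begin{lemma}\label{hull}
We have $|\mathscr B|=o(1)$ and $\|\tilde Y'-\bc\|_{L^\infty_\tau}=o(1)$.
\end{lemma}
\begin{proof}
On a component $(a,b)$ of $\mathscr B$, the function $\tilde Y$ is the chord of $Y$. Hence
\[
\int_a^b(\tau-a)(b-\tau)Y''\dd\tau=2\int_a^b(\tilde Y-Y)\,\dd\tau\ge0 .
\]
Since $\bc'\le-1/C$ on $[0,\tau_1]$, this implies $b-a\le C\int_a^b|Y''-\bc'|$. Summing over the components and using Theorem \ref{near} gives the first claim. On each component $\tilde Y'$ is the mean of $c$, and almost everywhere outside $\mathscr B$ it equals $c$. The second claim follows.
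\end{proof}

Set $\tilde y=y^\sharp+\ga^{-1}(\tilde Y-Y)$. By \eqref{sharp} and Lemma \ref{hull}, $\dot{\tilde y}\ge c_1$, and $h|\tilde y-y|=o(1)$ outside $\mathscr B$. Moreover,
\begin{equation}\label{path}
\tilde y=y^\sharp(0)+h^{-2}\tilde Y(\tau)+h^{-1}S(\tau),\qquad S(0)=0,\qquad\|S'\|_{L^2_\tau}\le C .
\end{equation}
Fix a real even $\chi\in C_c^\infty(\rr\setminus\{0\})$ with $\chi(b^{-1/2})=1$ for $b\in J$. Let $\widehat G=\chi$ and $\bn=N(\bc(\tau))$. Given $\tau_0\in[0,T]$, define $r$ by
\begin{equation}\label{r}
r_t=\partial_xD^\al r+\ga\partial_x^{-1}r+F,\qquad r(0)=0,\qquad
F=-\ga\bn\,G'\big(h(x-\tilde y)\big)\,\mathbf 1_{[\tau_0,T]}(\tau).
\end{equation}
We take $\tau_0=0$ except in the last step of the proof. The function $\widehat r$ is supported where $\xi/h\in\operatorname{supp}\chi$.

\begin{theorem}\label{rad}
For $0\le\tau\le\tau_*$ we have $\|r\|_\infty\le Ch$ and $\|r\|\le C$. If $q$ is smooth, real and even, then
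\begin{align}
\ga^{-1}\big(q(D/h)r_x\big)(t,\tilde y(t))&=\frac{\bn}{2\bc^2}\,q(\bc^{-1/2})+o(1),&&\tau_0+h^{1/2}\le\tau\le T,\label{self}\\
(q(D/h)r,r)&=\int_{\bc(\tau)}^{\bc(\tau_0)}q(b^{-1/2})N'(b)\,\dd b+o(1),&&\tau_0\le\tau\le T.\label{spec}
\end{align}
\end{theorem}

The absence of focusing is expressed by the following lemma.

\begin{lemma}\label{osc}
Let $K\subset\rr\setminus\{0\}$ be compact. There are $C$ and $n$ such that
\[
\Big|\int_I\int a(\zeta)\,\ee^{-\ii(\zeta B(s)+s/\zeta)}\dd\zeta\,\dd s\Big|\le C\|a\|_{C^n}
\]
for every smooth $a$ supported in $K$, every bounded interval $I\subset[0,\infty)$, and every concave nonincreasing function $B$ on $I$.
\end{lemma}
\begin{proof}
We may assume that $K\subset(0,\infty)$, that $I\subset[1,\infty)$, that $\|a\|_{C^n}=1$ and, by approximation, that $B$ is smooth. Let $\mu=B(s)/s$. By stationary phase \cite[Chapter VIII]{St}, the inner integral equals
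\[
s^{-1/2}\tilde a(\mu)\,\ee^{-2\ii P(s)}+O(s^{-3/2}),\qquad P=\sqrt{sB},
\]
uniformly in $\mu\in\rr$. Here $\tilde a(\mu)$ is a constant multiple of $\mu^{-3/4}a(\mu^{-1/2})$, and is zero outside a fixed interval $[\mu_1,\mu_2]\subset(0,\infty)$. The error term is integrable in $s$.

Where $B$ is positive, $\mu$ is decreasing. So the set where $\mu\in[\mu_1,\mu_2]$ is an interval, with endpoints $s_1\le s_2$. Since $B$ is nonincreasing, $\mu_1s_2\le\mu_2s_1$. On this interval,
\[
P''=\frac{sB''}{2P}-\frac{(B-sB')^2}{4P^3}\le-\frac{B^2}{4P^3}\le-\frac1{Cs_1}.
\]
The amplitude $s^{-1/2}\tilde a(\mu)$ has supremum and total variation $O(s_1^{-1/2})$. Van der Corput's second derivative test now bounds the integral of the main term by $Cs_1^{1/2}s_1^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rad}]
Let $\omega(\zeta)=\zeta^{-1}-h^\al\zeta|\zeta|^\al$. Duhamel's formula gives
\begin{equation}\label{duh}
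r(t,x)=-\frac{\ii h}{2\pi}\int_I\bn(\tau-hs)\int\zeta\chi(\zeta)\,\ee^{\ii(\zeta X(s)-s\omega(\zeta))}\dd\zeta\,\dd s,
\end{equation}
where $X(s)=h(x-\tilde y(t-s/h))$ and $I=\{s\ge0;\ \tau_0\le\tau-hs\le T\}\subset[0,\tau_*/h]$.

By \eqref{path}, $X(s)=-B(s)-S(\tau-hs)$, where $B(s)=h^{-1}\tilde Y(\tau-hs)+{\rm const}$ is concave and decreasing. So the double integral has the form in Lemma \ref{osc}, with the $s$-dependent amplitude
\[
a(\zeta,s)=\bn(\tau-hs)\,\zeta\chi(\zeta)\exp\big(\ii h^\al s\zeta|\zeta|^\al-\ii\zeta S(\tau-hs)\big).
\]
Since $\al\ge1$, we have $\sup_I\|a\|_{C^n}+\int_I\|\partial_sa\|_{C^n}\dd s\le C$. Write $a$ as its value at the left end of $I$ plus the integral of $\partial_sa$, and apply the lemma on subintervals of $I$. This gives $\|r\|_\infty\le Ch$. Then $\frac{\dd}{\dd t}\|r\|^2\le2\|r\|_\infty\|F\|_1\le C\ga$, so $\|r\|\le C$.

To prove \eqref{self}, apply $q(D/h)\partial_x$ to \eqref{duh} and put $x=\tilde y(t)$. Then $X(s)\ge0$, and $-\omega'\ge1/C$ on $\operatorname{supp}\chi$. Integration by parts shows that the inner integral is $O(\jp s^{-2})$. By Lemma \ref{hull} and \eqref{path}, $X(s)=\bc(\tau)s+o(1)$ for bounded $s$. Since $I\supset[0,h^{-1/2}]$, the left side of \eqref{self} equals
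\[
\frac{\bn}{2\pi}\int_0^\infty\!\!\int\zeta^2q\chi\,\ee^{\ii s(\bc\zeta-1/\zeta)}\dd\zeta\,\dd s+o(1).
\]
The inner integral is even in $s$. The function $\bc\zeta-1/\zeta$ vanishes at $\zeta=\pm\bc^{-1/2}$, with derivative $2\bc$. Fourier inversion gives \eqref{self}.

Finally, for $\tau_0\le\tau\le T$,
\begin{equation}\label{work}
\frac12\frac{\dd}{\dd t}(q(D/h)r,r)=(q(D/h)r,F)=\bn\,\big((q\chi)(D/h)r_x\big)(t,\tilde y).
\end{equation}
This is $O(\ga)$ by Bernstein's inequality. So \eqref{spec} follows from \eqref{self} and \eqref{law}, because $\bn/\bc=M(\bc)$.
\end{proof}

The term $(r^2)_x$ has size $\ga$ in $L^2$, which is not negligible on our time scale. We remove it by a normal form, as in \cite{Sh}.

\begin{lemma}\label{normal}
There is a real function $R(t)\in X_\infty$, with $R(0)=0$, such that for $0\le\tau\le\tau_*$
\[
R_t=V(R)+\ga\partial_x^{-1}R+F+E,\qquad\|E\|\le Ch^{5/2},
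\]
and $\|R-r\|\le Ch$, $\|R-r\|_\infty\le Ch^2$, $\|(R-r)_x\|_\infty\le Ch^3$. In particular $\|R_x\|_\infty\le C\ga$.
\end{lemma}
\begin{proof}
Let $\mathscr T$ be the bilinear Fourier multiplier with symbol
\[
\frac{\zeta_1+\zeta_2}{\zeta_1^{-1}+\zeta_2^{-1}-(\zeta_1+\zeta_2)^{-1}}=\frac{\zeta_1\zeta_2(\zeta_1+\zeta_2)^2}{\zeta_1^2+\zeta_1\zeta_2+\zeta_2^2},\qquad\zeta_j=\xi_j/h .
\]
On $(\operatorname{supp}\chi)^2$ the symbol agrees with a function in $C_c^\infty(\rr^2)$. Hence $\|\mathscr T(g_1,g_2)\|_p\le C\|g_1\|_\infty\|g_2\|_p$ for functions with the frequency support of $r$. Put $r_2=\mathscr T(r,r)$ and $R=r+r_2$. The factor $\zeta_1+\zeta_2$ ensures that $r_2\in X_\infty$. By the choice of the symbol,
\[
E=2\mathscr T(r,F+\partial_xD^\al r)-\partial_xD^\al r_2+(2rr_2+r_2^2)_x .
\]
The bounds follow from Theorem \ref{rad}, Bernstein's inequality and $\|F\|\le Ch^{3/2}$.
\end{proof}

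\section{Stability and Extinction}
We now show that the field $r$, with $\tau_0=0$, accounts for all the momentum lost by the soliton.

\begin{theorem}\label{stab}
If $\delta$ is small, then $T=\tau_1$, and $\|u-Q_{\bc}(\cdot-y)-r\|=o(1)$ on $[0,\tau_1]$.
\end{theorem}

We need to know the work done by the source on the true solution.

\begin{lemma}\label{uf}
For $0\le\tau\le T$ we have $\int_0^\tau\ga^{-1}(u,F)\,\dd\tau'=\frac12\int_0^\tau M(\bc)^2\dd\tau'+o(1)$.
\end{lemma}
\begin{proof}
Replace $\tilde y$ by $y$ in $F$. This changes $\ga^{-1}(u,F)$ by at most $C(A_{\tilde y}+A_y)$ on $\mathscr B$, and by $o(1)A_y$ elsewhere. By Lemmas \ref{smooth}(ii) and \ref{hull},
\begin{equation}\label{uf1}
\ga^{-1}(u,F)=\bn\int G''W\,\dd Z+o(1)\quad\text{in }L^1_\tau .
\end{equation}
Let $k=\bc(\tau)^{-1/2}$. Let $\theta$ be smooth, equal to $1$ for $Z\le1$ and to $0$ for $Z\ge2$. Define
\[
\ff(\tau,Z)=\bn k\,\theta(Z)\int_{-\infty}^Z\sin\big(k(Z-Z')\big)\,G''(Z')\,\dd Z' .
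\]
This is a Schwartz function of $Z$, smooth in $\tau$. It satisfies $\bc\,\ff_{ZZ}+\ff=\bn G''$ for $Z\le1$. Since $G$ is even and $\chi(k)=1$, we also have $\ff_Z(\tau,0)=-\frac12\bn k^4$.

Testing \eqref{eq} against $\ff(\tau,hz)$, and using $\|u\|\le C$, gives
\begin{equation}\label{test}
h\frac{\dd}{\dd\tau}\int\ff(\tau,hz)u\,\dd x=\int(\dot y\,\ff_{ZZ}+\ff)W\,\dd Z+\int\ff_Z(\tau,hz)u^2\dd x+O(h^{1/2}).
\end{equation}
The integral in $\tau$ of the left side is $O(h^{1/2})$.

By \eqref{ydot}, Lemma \ref{relax} and Theorem \ref{near}, $\dot y=\bc+o(1)$ in $L^2_\tau$. By Lemma \ref{smooth}(iii), the region $Z\ge1$ is negligible. So the first term on the right of \eqref{test} is $\bn\int G''W\,\dd Z+o(1)$ in $L^1_\tau$.

By Lemma \ref{smooth}(i), summed dyadically, the region $|z|\ge\ell$ contributes $O(h+\ell^{-2})$ in $L^1_\tau$ to the second term. By Lemma \ref{relax}, that term therefore equals
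\[
\ff_Z(\tau,0)\bn+o(1)=-\tfrac12M(\bc)^2+o(1)\quad\text{in }L^1_\tau .
\]
The lemma follows on integrating \eqref{test} and using \eqref{uf1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $v=u-R$ and $\mathscr E=\|v\|^2-\bn$, so that $\mathscr E(0)=o(1)$. The linear part of \eqref{eq} is skew-symmetric. Hence
\begin{equation}\label{entropy}
\frac{\dd}{\dd\tau}\|v\|^2=-\frac2\ga\Big[\int R_xv^2\dd x+(u,F)-(R,F)+(v,E)\Big].
\end{equation}
We have $\ga^{-1}(v,E)=O(h^{1/2})$. By \eqref{self}, \eqref{work} and Lemma \ref{normal},
\[
\ga^{-1}(R,F)=\tfrac12M(\bc)^2+o(1)\quad\text{in }L^1_\tau .
\]

Write $v=Q_c(z)+g$, where $g=\eta-R$. By Lemma \ref{relax}, $\int Q_c|g|=o(1)$ in $L^1_\tau$. It follows that $\|g\|^2=\mathscr E+o(1)$ in $L^1_\tau$. Since $\|R_x\|_\infty\le C\ga$,
\[
\ga^{-1}\int R_xv^2=\ga^{-1}\int r_xQ_c(z)^2+O(|\mathscr E|)+o(1)\quad\text{in }L^1_\tau .
\]
The first term on the right is bounded. We have $\|r_{xx}\|_\infty\le Ch^3$, and $h|\tilde y-y|=o(1)$ outside $\mathscr B$. So outside $\mathscr B$ this term equals $\ga^{-1}r_x(t,\tilde y)\bn+o(1)$. By \eqref{self} and Lemma \ref{hull}, it is $\frac12M(\bc)^2+o(1)$ in $L^1_\tau$.

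Now integrate \eqref{entropy} and use Lemma \ref{uf}. The main terms add up to $-\int_0^\tau M(\bc)^2$, which equals $\bn(\tau)-\bn(0)$ by \eqref{law}. Therefore
\[
|\mathscr E(\tau)|\le o(1)+C\int_0^\tau|\mathscr E|\,\dd\tau',
\]
and so $\mathscr E=o(1)$ on $[0,T]$.

Since $\|R\|_\infty\le Ch$, we have $v\in\uu$, $c(v)=\bc+o(1)$ and $y(v)=y+o(1)$. Lemma \ref{compact} gives $\|v-Q_{\bc}(\cdot-y)\|=o(1)$, which is the asserted estimate on $[0,T]$. In particular $\dist(u)=o(1)$ on $[0,T]$. This improves \eqref{boot}, so $T=\tau_1$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\tau_1<\tau_*$ so that $N_1=N(\bc(\tau_1))$ satisfies
\[
5N_1^{1/2}+N_1+\int_{\tau_1}^{\tau_*}\bc\,\dd\tau<\e .
\]
Let $y$, $r$ and $R$ be as above, and extend $y$ as a constant for $\tau\ge\tau_1$.

Part (ii) is contained in Theorem \ref{rad}. For $\tau\le\tau_1$, part (iii) follows from \eqref{spec} by approximating indicator functions from above and below. The error is $o(1)$ uniformly in $k$, because the limiting measure has no atoms. For $\tau\ge\tau_1$ the function $|\widehat r\,|$ does not change, and the error is at most $N_1+o(1)$. The bound for $y$ in (i) follows from $\dot y=\bc+o(1)$ in $L^2_\tau$ and the choice of $\tau_1$. The first bound in (i) holds on $[0,\tau_1]$ by Theorem \ref{stab}. It remains to prove it on $[\tau_1,\tau_*]$.

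Let $C_1$ be a constant such that $\|R_x\|_\infty\le C_1\ga$ on $[0,\tau_*]$. Choose $\tau_2\in(\tau_1,\tau_*)$ with $C_1(\tau_*-\tau_2)\le\frac12$. Apply Theorem \ref{stab} with $\tau_2$ in place of $\tau_1$, and call the resulting field $r^*$.

At $\tau=\tau_1$ both decompositions hold. The two fields are $O(h)$ in $L^\infty$, so the two centers differ by $o(1)$, and hence $\|r^*-r\|=o(1)$ at that time. On $[\tau_1,\tau_2]$ the field $r$ evolves by the linear group, which is unitary. The field $r^*$ is the sum of the linear evolution of its value at $\tau_1$ and a field of the form \eqref{r} with $\tau_0=\tau_1$. By \eqref{spec}, the latter has squared norm at most $N_1+o(1)$. Since also $\|Q_{\bc}\|^2\le N_1$, we get
\[
\|u-R\|\le2N_1^{1/2}+o(1)\qquad\text{on }[\tau_1,\tau_2].
\]

Identity \eqref{entropy} holds on all of $[0,\tau_*]$, and $F=0$ for $\tau>\tau_1$. Hence on $[\tau_2,\tau_*]$
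\[
\frac{\dd}{\dd\tau}\|u-R\|\le C_1\|u-R\|+Ch^{1/2}.
\]
By the choice of $\tau_2$, $\|u-R\|\le4N_1^{1/2}+o(1)$ there. Consequently, on $[\tau_1,\tau_*]$,
\[
\|u-Q_{\bc}(\cdot-y)-r\|\le5N_1^{1/2}+o(1)\le\e
\]
when $\delta$ is small.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BKV} R. Badreddine, R. Killip, M. Vi\c san, Orbital stability of Benjamin-Ono multisolitons, arXiv:2509.14153.
\bibitem{BK} T. Buckmaster, H. Koch, The Korteweg-de Vries equation at $H^{-1}$ regularity, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015).
\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, Arch. Rational Mech. Anal. 70 (1979).
\bibitem{EL} A. Esfahani, S. Levandosky, Solitary waves of the rotation-generalized Benjamin-Ono equation, arXiv:1105.5369.
\bibitem{GS} V. M. Galkin, Yu. A. Stepanyants, On the existence of stationary solitary waves in a rotating fluid, J. Appl. Math. Mech. 55 (1991).
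\bibitem{GV} J. Ginibre, G. Velo, Commutator expansions and smoothing properties of generalized Benjamin-Ono equations, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 51 (1989).
\bibitem{G} R. Grimshaw, Evolution equations for weakly nonlinear, long internal waves in a rotating fluid, Stud. Appl. Math. 73 (1985).
\bibitem{GHO} R. Grimshaw, J.-M. He, L. A. Ostrovsky, Terminal damping of a solitary wave due to radiation in rotational systems, Stud. Appl. Math. 101 (1998).
\bibitem{GH} R. Grimshaw, K. Helfrich, Long-time solutions of the Ostrovsky equation, Stud. Appl. Math. 121 (2008).
\bibitem{GHJ} R. Grimshaw, K. Helfrich, E. R. Johnson, Experimental study of the effect of rotation on nonlinear internal waves, Phys. Fluids 25 (2013).
\bibitem{GSS} R. Grimshaw, N. F. Smyth, Yu. A. Stepanyants, Decay of Benjamin-Ono solitons under the influence of dissipation, Wave Motion 78 (2018).
\bibitem{Ho} J. Holmer, Dynamics of KdV solitons in the presence of a slowly varying potential, Int. Math. Res. Not. (2011).
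\bibitem{HZ} J. Holmer, K. Z. Zhang, Benjamin-Ono soliton dynamics in a slowly varying potential revisited, arXiv:2106.02971.
\bibitem{KM} V. I. Karpman, E. M. Maslov, Perturbation theory for solitons, Sov. Phys. JETP 46 (1977).
\bibitem{Ka} T. Kato, On the Cauchy problem for the (generalized) Korteweg-de Vries equation, Adv. Math. Suppl. Stud. 8 (1983).
\bibitem{KN} D. J. Kaup, A. C. Newell, Solitons as particles, oscillators, and in slowly changing media: a singular perturbation theory, Proc. Roy. Soc. London A 361 (1978).
\bibitem{KeM} C. E. Kenig, Y. Martel, Asymptotic stability of solitons for the Benjamin-Ono equation, Rev. Mat. Iberoam. 25 (2009).
\bibitem{KLV} R. Killip, T. Laurens, M. Vi\c san, Sharp well-posedness for the Benjamin-Ono equation, Invent. Math. 236 (2024).
\bibitem{Le} A. I. Leonov, The effect of the Earth's rotation on the propagation of weak nonlinear surface and internal long oceanic waves, Ann. New York Acad. Sci. 373 (1981).
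\bibitem{LM1} F. Linares, A. Milan\'es, A note on solutions to a model for long internal waves in a rotating fluid, Mat. Contemp. 27 (2004).
\bibitem{LM2} F. Linares, A. Milan\'es, Local and global well-posedness for the Ostrovsky equation, J. Differential Equations 222 (2006).
\bibitem{LV} Y. Liu, V. Varlamov, Stability of solitary waves and weak rotation limit for the Ostrovsky equation, J. Differential Equations 203 (2004).
\bibitem{MM} Y. Martel, F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, Arch. Ration. Mech. Anal. 157 (2001).
\bibitem{MV} F. Merle, L. Vega, $L^2$ stability of solitons for KdV equation, Int. Math. Res. Not. (2003).
\bibitem{Mi} R. M. Miura, Korteweg-de Vries equation and generalizations. I, J. Math. Phys. 9 (1968).
\bibitem{Mu} C. Mu\~noz, On the soliton dynamics under slowly varying medium for generalized Korteweg-de Vries equations, Anal. PDE 4 (2011).
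\bibitem{O} L. A. Ostrovsky, Nonlinear internal waves in a rotating ocean, Oceanology 18 (1978).
\bibitem{Sh} J. Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations, Comm. Pure Appl. Math. 38 (1985).
\bibitem{St} E. M. Stein, Harmonic Analysis, Princeton University Press, 1993.
\bibitem{Sun} R. Sun, Complete integrability of the Benjamin-Ono equation on the multi-soliton manifolds, Comm. Math. Phys. 383 (2021).
\bibitem{Ts} K. Tsugawa, Well-posedness and weak rotation limit for the Ostrovsky equation, J. Differential Equations 247 (2009).
\bibitem{WH} R. W. S. Westdorp, H. J. Hupkes, Soliton amplification in the Korteweg-de Vries equation by multiplicative forcing, arXiv:2404.01755.
\bibitem{Wu} Y. Wu, Simplicity and finiteness of discrete spectrum of the Benjamin-Ono scattering operator, SIAM J. Math. Anal. 48 (2016).
\end{thebibliography}

\end{document}
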